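\documentclass[12pt]{article}
\usepackage{amsmath,amssymb}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newcommand{\R}{\mathbb{R}}
\newcommand{\Var}{\operatorname{Var}}
\newcommand{\bu}{\bar u}
\newcommand{\eop}{\hfill$\blacksquare$\medskip}

\begin{document}

\begin{center}
{\LARGE Breakdown of Large Solutions of\\[4pt]
Hyperbolic Systems in One Dimension}
\end{center}
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}

\paragraph{Abstract.}
We consider quasilinear hyperbolic systems of $n$ equations on the line.
John proved in 1974 that, for a genuinely nonlinear system, every small
nonzero compactly supported disturbance of a constant state breaks down in
finite time. We remove the smallness assumption for all systems with a
convex entropy. More precisely, among disturbances of finite total
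variation and of any size, a nonconstant global classical solution exists
if and only if the constant state carries a traveling wave. We also
classify the compactly supported global solutions when one family is
degenerate. In particular, a compactly supported disturbance of a
nonisentropic polytropic gas stays smooth only if its velocity and
pressure are constant. Finally, we show that while a solution and its total
variation stay bounded, breakdown requires the focusing of a family that is
not linearly degenerate. This proves Majda's no-shock conjecture in one
dimension within the class of solutions of bounded variation.

\section{Introduction}

This paper is concerned with the life span of solutions of the system
\begin{equation}
u_t+A(u)u_x=0,\qquad x\in\R,\ t\ge0,  \label{sys}
\end{equation}
where $A$ is a smooth $n\times n$ matrix function on an open set
$\Omega\subset\R^n$, $n\ge2$. A classical solution is a $C^1$ function with
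values in $\Omega$ that satisfies (\ref{sys}). It is global if it is defined
for all $t\ge0$. Such systems govern plane waves in gases and elastic
solids, and the flow of blood in arteries. A basic question is whether a
localized disturbance of a constant state can stay smooth forever.

For small disturbances the answer is classical. After the work of Lax
\cite{Lax64} on two equations, John \cite{John} proved that if the system is
strictly hyperbolic and genuinely nonlinear, then every sufficiently small
nonzero disturbance with compact support breaks down. Liu \cite{Liu} allowed
some linearly degenerate families, which covers gas dynamics. H\"ormander
\cite{Hor} found the asymptotic life span, and Li, Zhou and Kong \cite{LZK}
weakened genuine nonlinearity. In all these works smallness is used to
separate the $n$ families of waves before they can alter one another.

For large data and $n\ge3$ this separation is not available, and the
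results known to us concern special data. Sideris \cite{Sid} assumes that
certain averages of the data are large. Li, Xu and Yin \cite{LXY} describe
the singularity for a particular class of large data. For the nonisentropic
Euler equations, the theorems of \cite{CYZ,CPZ,CCZ} require either a
compression stronger than a threshold set by the entropy profile, or an
extra condition at infinity. We settle the question for all data with
\begin{equation}
u(0,\cdot)=u_0\in C^1(\R),\qquad u_0'\in L^1(\R),\qquad
\lim_{x\to\pm\infty}u_0(x)=\bu\in\Omega,  \label{data}
\end{equation}
under the following two hypotheses.
\begin{itemize}
\item[(H1)] The matrix $A(\bu)$ has $n$ distinct real eigenvalues.
\item[(H2)] There are $\eta,q\in C^2(\Omega)$ with $\nabla q=\nabla\eta\,A$
such that $\eta\ge0$ in $\Omega$, $\eta(\bu)=0$, and $\nabla^2\eta(\bu)$ is
positive definite.
\end{itemize}
Hypothesis (H2) holds for every system of conservation laws on a convex set
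$\Omega$ that has an entropy with positive definite Hessian: subtract from
the entropy its tangent plane at $\bu$. Away from $\bu$ the eigenvalues may
cross.

Near $\bu$, let $\lambda_1<\dots<\lambda_n$ be the eigenvalues of $A$, let
$r_i$ be smooth unit right eigenvectors, and let $l_i$ be the left
eigenvectors with $l_ir_j=\delta_{ij}$. Define the curve $c_i$ by
$c_i'=r_i(c_i)$, $c_i(0)=\bu$. We call the $i$-th family \emph{degenerate}
if $\lambda_i\circ c_i$ is constant on $[0,h_0]$ or on $[-h_0,0]$ for some
$h_0>0$. A family that is genuinely nonlinear at $\bu$, that is,
$\nabla\lambda_i\cdot r_i(\bu)\ne0$, is not degenerate. A degenerate family
has the global solutions
\begin{equation}
u=c_i\bigl(h(x-\lambda_i(\bu)t)\bigr),  \label{tw}
\end{equation}
where $h\in C_c^\infty(\R)$ takes its values in the interval just mentioned.
Our main result, Theorem \ref{main}, says that if there are no such
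traveling waves, then every nonconstant solution breaks down.

It is also natural to ask how a large solution breaks down. Majda
\cite[p.~89]{Maj} conjectured that shocks never form from smooth data if all
families are linearly degenerate, that is,
$\nabla\lambda_i\cdot r_i\equiv0$. In one dimension this was verified for
data of small total variation \cite{Bre,Yan}, and for large data when the
system is diagonal or has a special block structure \cite{LP,LPYZ}. We prove
it for every strictly hyperbolic system, as long as the total variation does
not tend to infinity.

Our method resembles the treatment of hyperbolic systems on networks by
Ruan, Clark, Zhao and Curcio \cite{RCZC}. They cut the domain into regions
by characteristics and solve integral equations in one region after another,
each characteristic variable taking its data from its own piece of the
boundary. We work with wedges in the $(t,x)$-plane, each of which
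contains one characteristic direction. The other $n-1$ families take their
data from one side of the wedge, where the preceding wedge has already shown
the solution to be small. The remaining family is controlled at $t=\infty$
by the entropy. In this way we go around the region where the solution is
large and never estimate it there. Several ingredients are borrowed. The
wave decomposition is John's. Lemma \ref{basic} is a form of Glimm's
interaction estimate for smooth solutions (cf.~\cite{Gli,Sch,Bre,Zhou}).
Solving sideways is familiar from boundary control \cite{LR}. The wedge
argument is a quantitative version of the fact that a solution adjacent to a
constant state is a simple wave \cite{Lax57}.

The estimates that we need are collected in Section 2. The rest of the paper
has two parts. Sections 3 and 4 deal with global solutions, first without
degenerate families and then with one. Section 5 applies the same wedges at
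a finite singular point. Section 6 discusses the scope of the results.

\section{The wave estimates}

In this section, $\bu$ is any state satisfying (H1), and $u$ is a classical
solution on $[0,T)\times\R$, $T\le\infty$. Choose $d>0$ so small that the
closed ball $B$ of radius $3d$ about $\bu$ lies in $\Omega$, the functions
$\lambda_i,r_i,l_i$ are smooth on $B$, and the intervals
$\Lambda_i=\lambda_i(B)$ are pairwise disjoint. The letter $C$ denotes
constants that depend only on the system and on $B$. The slope of a line
always means $dx/dt$, and $\Var(u;\gamma)$ is the variation of $u$ along
$\gamma$.

Since $u$ may be far from $\bu$, we truncate the speeds. Let
$\pi:\R^n\to B$ be smooth, with $\pi(u)=u$ for $|u-\bu|\le2d$, and put
\[
\mu_i=\lambda_i(\pi(u)),\qquad w_i=l_i(\pi(u))\,u_x,\qquad
\omega_i=w_i\,(dx-\mu_i\,dt).
\]
The function $\mu_i$ is $C^1$ with values in $\Lambda_i$. Hence the problem
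$\partial_tX_i=\mu_i(t,X_i)$, $X_i(0,y)=y$, defines curves $x=X_i(t,y)$ that
fill $[0,T)\times\R$. We call them \emph{$i$-curves}, and we call
$y=y_i(t,x)$ the \emph{$i$-label} of $(t,x)$. For $i\ne j$, an $i$-curve and
a $j$-curve meet at most once. Let
\[
J_i=\partial_yX_i>0,\qquad W_i(t,y)=w_i(t,X_i(t,y))\,J_i(t,y).
\]
Then $\omega_i=W_i\,dy_i$ and $\partial_t\log J_i=\partial_x\mu_i$.

Where $|u-\bu|<2d$, the $i$-curves are characteristics, and
\begin{equation}
du=\sum_ir_i(u)\,\omega_i,\qquad
\partial_tW_i=J_i\sum_{j\ne k}\gamma_{ijk}(u)\,w_jw_k  \label{wave}
\end{equation}
with smooth $\gamma_{ijk}$. The first identity restates (\ref{sys}). For the
second, let $v(t,y)=u(t,X_i(t,y))$ and
$\beta_i(\xi,\zeta)=(Dl_i\,\xi)\zeta-(Dl_i\,\zeta)\xi$. Mollification shows
that, for any $C^1$ function $v$,
\[
\partial_t(l_i(v)v_y)-\partial_y(l_i(v)v_t)=\beta_i(v_t,v_y)
\]
in the sense of distributions. Here $l_i(v)v_t=0$ and $l_i(v)v_y=W_i$. The
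right side is the continuous function
$J_i\beta_i(u_t,u_x)=-J_i\sum_{j,k}\lambda_jw_jw_k\beta_i(r_j,r_k)$, and the
terms with $j=k$ vanish because $\beta_i$ is antisymmetric.

For a $\sigma$-compact set $D\subset[0,T)\times\R$, let $D(t)$ be its slice
at time $t$. Let $W_i^*(y)$ be the supremum of $|W_i(t,y)|$ over all $t$
with $(t,X_i(t,y))\in D$, or zero if there is no such $t$. Define
\[
V_i(D)=\int_\R W_i^*\,dy,\qquad V(D)=\sum_iV_i(D),\qquad
I(D)=\sum_{j\ne k}\iint_D|w_jw_k|\,dx\,dt.
\]
Below, $\Gamma_i$ always denotes a finite union of segments or rays that lie
in $D$ and are transversal to the $i$-curves.

\begin{lemma}\label{basic}
Suppose that $|u-\bu|\le d$ in $D$.
\begin{itemize}
\item[(a)] $I(D)\le C\sum_{j\ne k}V_j(D)V_k(D)$.
\item[(b)] Let $\gamma\subset D$ be an arc of an $i$-curve, or an interval
of a line which is horizontal or has slope outside $\bigcup_j\Lambda_j$.
Then $\Var(u;\gamma)\le CV(D)$. In the first case,
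$\sum_{j\ne i}\int_\gamma|w_j|\,dt\le CV(D)$ as well.
\item[(c)] If every point of $D$ is joined to $\Gamma_i$ by an arc of an
$i$-curve in $D$, then $V_i(D)\le\int_{\Gamma_i}|\omega_i|+CI(D)$.
\item[(d)] Let $V_i(D)<\infty$. Suppose that for almost every $y$, either
$(t,X_i(t,y))\notin D$ for all $t$ near $T$, or $W_i(t,y)\to0$ as $t\to T$.
Then $\int_{D(t)}|w_i|\,dx\to0$ as $t\to T$.
\end{itemize}
\end{lemma}

\paragraph{Proof.}
For $j\ne k$ the map $(t,x)\mapsto(y_j,y_k)$ is one-to-one, and
\[
|\lambda_j-\lambda_k|\,|w_jw_k|\,dx\,dt=|\omega_j\wedge\omega_k|
=|W_jW_k|\,dy_j\,dy_k .
\]
This gives (a). In (b), each label $y_j$ is constant or strictly monotone
along $\gamma$. Hence $\int_\gamma|\omega_j|\le V_j(D)$, and both assertions
follow. By (\ref{wave}) and $J_i\,dy=dx$,
\begin{equation}
\iint_{\{(t,X_i(t,y))\in D\}}|\partial_tW_i|\,dt\,dy\le CI(D).
\label{source}
\end{equation}
Integrating $\partial_tW_i$ along the arcs that lead to $\Gamma_i$, and then
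in $y$, we obtain (c). Finally, (d) follows by dominated convergence in $y$,
with the majorant $W_i^*$. \eop

We next show that small data on the sets $\Gamma_i$ make the solution small
in $D$. Let $\phi$ be a nonconstant affine function of $(t,x)$. We say that
$D$ is \emph{determined by $\Gamma_1,\dots,\Gamma_n$ with respect to $\phi$}
if the following two conditions hold.
\begin{itemize}
\item For some $c_\infty\le\infty$, we have $\phi<c_\infty$ in $D$, and
$D_c=D\cap\{\phi\le c\}$ is a compact subset of $[0,T)\times\R$ for each
$c<c_\infty$.
\item For each $i$, every point of $D\setminus\Gamma_i$ is joined to
$\Gamma_i$ by an arc of an $i$-curve in $D$ along which $\phi$ strictly
decreases.
\end{itemize}
These arcs may run forward in time for some families and backward for
others.

\begin{lemma}\label{small}
There is an $\varepsilon_0>0$ with the following property. Let $D$ be
determined by $\Gamma_1,\dots,\Gamma_n$. Suppose that
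\[
a=\sum_i\int_{\Gamma_i}|\omega_i|\le\varepsilon_0,\qquad
e=\sup_{\Gamma_j}|u-\bu|\le\varepsilon_0\quad\text{for some }j.
\]
Then $|u-\bu|\le e+Ca\le d/2$ in $D$, $V(D)\le2a$, and $I(D)\le Ca^2$.
\end{lemma}

\paragraph{Proof.}
If $|u-\bu|\ge d$ somewhere in $D$, let $P$ be such a point with the least
value of $\phi$, and put $c_*=\phi(P)$. Otherwise put $c_*=c_\infty$. For
$c<c_*$, Lemma \ref{basic} applies to $D_c$ and gives
\[
V(D_c)\le a+CI(D_c),\qquad I(D_c)\le C\bigl(a+CI(D_c)\bigr)^2.
\]
The function $c\mapsto I(D_c)$ is continuous and vanishes for very negative
$c$. Hence, if $\varepsilon_0$ is small, $I(D_c)\le Ca^2$ and $V(D_c)\le2a$
for all $c<c_*$. By Lemma \ref{basic}(b) along the $j$-curves,
$|u-\bu|\le e+Ca\le d/2$ in $D_c$.

If the point $P$ existed, it would not lie on $\Gamma_j$. It would therefore
be a limit of points of $D$ with $\phi<c_*$, and $|u(P)-\bu|\le d/2$, which
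is false. Thus $c_*=c_\infty$, and we let $c\uparrow c_\infty$. \eop

\section{The nondegenerate system}

In this section, we prove the main result. No bound on the solution or on
its derivatives is assumed.

\begin{theorem}\label{main}
Assume (H1) and (H2). Then (\ref{sys}) has a global classical solution with
nonconstant initial data satisfying (\ref{data}) if and only if some family
is degenerate. In particular, if every family is genuinely nonlinear at
$\bu$, then no nonconstant data (\ref{data}), of whatever size, give a
global classical solution.
\end{theorem}

\paragraph{Proof.}
A degenerate family has the solutions (\ref{tw}). Conversely, let $u$ be a
global solution satisfying (\ref{data}), and assume that no family is
degenerate. We may take $\bu=0$ and $q(0)=0$. Since $\eta$ has a minimum at
$0$, both $\nabla\eta$ and $\nabla q$ vanish there. Reducing $d$, we have
$\eta\ge C^{-1}|u|^2$ and $|q|\le C|u|^2$ for $|u|\le d$. Fix slopes
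\[
\sigma_0<\sigma_0'<\Lambda_1<\sigma_1<\Lambda_2<\dots<\Lambda_n<\sigma_n
\]
and a number $L>\max(|\sigma_0|,|\sigma_n|)$ such that $|q|\le L\eta$ for
$|u|\le d$. We call a ray going to $t=+\infty$ \emph{good} if $u$ has finite
variation on it and tends to $0$ along it.

\paragraph{Step 1: The outer regions.}
For large $R$, let
\[
D^+=\{t\ge0,\ x\ge R+\sigma_nt\},\qquad
D^-=\{t\ge0,\ x\le-R+\sigma_0't\}.
\]
These sets are determined by their parts on $t=0$, with respect to
$x-\sigma_0t$ and $\sigma_nt-x$, respectively. By (\ref{data}), Lemma
\ref{small} applies when $R$ is large. Letting $R\to\infty$ in that lemma
shows that $u(t,\pm\infty)=0$ for each $t$. Now fix $R$. Every $i$-curve
eventually stays outside $D^\pm$. Hence Lemma \ref{basic}(d) gives
\begin{equation}
\Var(u;D^\pm(t))\to0\quad\text{as }t\to\infty.  \label{outer}
\end{equation}
By this and Lemma \ref{basic}(b), the ray $x=R+\sigma_nt$ is good.

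Integrate $\eta(u)_t+q(u)_x=0$ over the trapezoid $0\le t\le t_1$,
$|x|\le R+L(2t_1-t)$. Its lateral sides lie in $D^\pm$, where
$|q|\le L\eta$. Therefore
\begin{equation}
\int_{|x|\le R+Lt_1}\eta(u(t_1,x))\,dx\le
\int_{|x|\le R+2Lt_1}\eta(u_0)\,dx=o(t_1)\quad\text{as }t_1\to\infty.
\label{entropy}
\end{equation}

\paragraph{Step 2: Crossing one wedge.}
We claim that there is an $\varepsilon_1>0$ with the following property.
\emph{Suppose that the $m$-th family is not degenerate. Let $\Gamma$ be a
good ray of slope $\sigma_m$ with initial point $P_0$ and
$a_0=\Var(u;\Gamma)\le\varepsilon_1$. Let $\ell$ be the ray of slope
$\sigma_{m-1}$ from $P_0$, and let $Z$ be the closed wedge between $\ell$
and $\Gamma$. Then $|u|\le d$ in $Z$, the ray $\ell$ is good, and}
\begin{equation}
V(Z)\le Ca_0,\qquad \Var(u;Z(t))\to0\quad\text{as }t\to\infty.
\label{wedge}
\end{equation}

Write $\ell(s)=P_0+s(1,\sigma_{m-1})$, $s\ge0$. The $m$-label $y(s)$ of
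$\ell(s)$ decreases with $s$. Let $Z_s=Z\cap\{y_m\ge y(s)\}$. These sets
increase to $Z$. Starting from a point of $Z_s$, follow the $j$-curve
forward if $j>m$ and backward if $j<m$. In both cases $y_m$,
$x-\sigma_{m-1}t$ and $x-\sigma_mt$ increase, so the curve stays in $Z_s$
until it reaches $\Gamma$. The $m$-curve, followed backward, reaches
$\Gamma$ or $\ell[0,s]$. Take $\sigma>\sigma_m$, with
$\sigma<\Lambda_{m+1}$ if $m<n$. Then $Z_s$ is determined, with respect to
$\sigma t-x$, by
\[
\Gamma_j=\Gamma\quad(j\ne m),\qquad \Gamma_m=\Gamma\cup\ell[0,s].
\]
On $\Gamma$ we have $|u|\le a_0$. The quantity $a$ of Lemma \ref{small} is
at most
\[
a(s)=C_0a_0+b(s),\qquad b(s)=\int_{\ell[0,s]}|\omega_m|,
\]
where $C_0\ge1$ is a constant. The function $b$ is continuous and $b(0)=0$.

Suppose that $a(s)\le\varepsilon_0$, so that Lemma \ref{small} applies to
$Z_s$. Every $m$-curve with label $y\ge y(s)$ enters $Z_s$ and remains
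there. By Lemma \ref{basic}(b), the limit
\[
U(y)=\lim_{t\to\infty}u(t,X_m(t,y))
\]
exists. By (\ref{source}), $W_m(t,y)$ has a limit $W_\infty(y)$ for almost
every such $y$, and $|W_\infty|\le W_m^*$. We show that $W_\infty=0$.

Integrate $u_x=\sum_jw_jr_j$ at time $t$ from $X_m(t,y)$ to $\Gamma$. The
curves of the families $j\ne m$ eventually stay outside $Z$. By Lemma
\ref{basic}(d), their contributions tend to zero. We write the term $j=m$ as
an integral over labels and use dominated convergence. Since $u\to0$ along
$\Gamma$, we find
\begin{equation}
U(y)=-\int_y^\infty W_\infty(z)\,r_m(U(z))\,dz,  \label{profile}
\end{equation}
and the convergence to $U$ is uniform on bounded intervals of labels. Put
$h(y)=-\int_y^\infty W_\infty\,dz$. Then $|h|\le2\varepsilon_0$, and we may
assume $2\varepsilon_0\le d$. The function $c_m\circ h$ also satisfies
(\ref{profile}), so $U=c_m\circ h$ by Gronwall's inequality. Moreover,
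\[
\xi(y):=\lambda_m(U(y))=\lim_{t\to\infty}X_m(t,y)/t .
\]
Hence $\xi$ is continuous and nondecreasing, with
$\xi(\infty)=\lambda_m(0)$.

Suppose that $h\not\equiv0$. The values of $h$, together with $0$, then
cover an interval $[0,h_0]$ or $[-h_0,0]$. Since the family is not
degenerate, $\xi\not\equiv\lambda_m(0)$. Thus there are labels $y'<y''$ with
$\xi(y')<\xi(y'')<\lambda_m(0)$. On $[y',y'']$ the continuous function $U$
does not vanish. It follows that, for large $t$, $\eta(u)$ has a fixed
positive lower bound between $X_m(t,y')$ and $X_m(t,y'')$. This interval
lies in $|x|\le Lt$, and its length is $(\xi(y'')-\xi(y'))t+o(t)$. Since
$\eta\ge0$ everywhere, this contradicts (\ref{entropy}). Hence $h\equiv0$
and $W_\infty=0$ almost everywhere.

We may now integrate $\partial_tW_m$ from $\ell[0,s]$ to $t=\infty$. By
(\ref{source}) and Lemma \ref{small}, $b(s)\le CI(Z_s)\le C_1a(s)^2$. We
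have shown that
\[
a(s)\le C_0a_0+C_1a(s)^2\qquad\text{whenever }a(s)\le\varepsilon_0 .
\]
Choose $\varepsilon_1$ with
$2C_0\varepsilon_1<\min\{\varepsilon_0,1/(2C_1)\}$. By continuity,
$a(s)\le2C_0a_0$ for all $s$. Letting $s\to\infty$ gives $|u|\le d$ in $Z$
and $V(Z)\le4C_0a_0$. Lemma \ref{basic}(d) now applies in $Z$ to every
family, which proves (\ref{wedge}). By (\ref{wedge}) and Lemma
\ref{basic}(b), $\ell$ is good. The claim is proved.

\paragraph{Step 3: Return to $t=0$.}
Every good ray contains a good subray on which the variation is at most
$\varepsilon_1$. We can therefore apply Step 2 for $m=n,n-1,\dots,1$,
starting from the ray of Step 1. The last ray has slope
$\sigma_0<\sigma_0'$, so it eventually lies in $D^-$. For large $t$, the
slices of $D^\pm$ and of the $n$ wedges cover $\R$. By (\ref{outer}) and
(\ref{wedge}),
\[
\sup_x|u(t,x)|\le\Var u(t,\cdot)\to0\quad\text{as }t\to\infty .
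\]
The trapezoid $0\le t\le t_1$, $|x|\le N+Lt$ is determined by its top side
with respect to $-t$. For large $t_1$, Lemmas \ref{small} and
\ref{basic}(b) give
\[
\Var(u_0;[-N,N])\le C\Var u(t_1,\cdot).
\]
Letting $t_1\to\infty$, and then $N\to\infty$, we conclude that $u_0$ is
constant. \eop

\paragraph{\emph{Remark:}}
Hypothesis (H2) cannot be omitted. The system
\[
v_t+(-2+\tanh(v-z))v_x=0,\qquad z_t+(2+\tanh(z-v))z_x=0
\]
is strictly hyperbolic, genuinely nonlinear, and invariant under
$(v,z)\mapsto(v+1,z+1)$. It therefore defines a system for
$u=e^{v-z+2\pi iv}\in\mathbb{C}\setminus\{0\}$. Let $v(0,\cdot)$ rise
smoothly from $0$ to $1$ within $[-2,-1]$, and let $z(0,\cdot)$ do the same
within $[1,2]$. The solution consists of two rarefaction waves that move
apart. It is global, and $u(0,x)=1$ for $|x|\ge2$.

\section{A degenerate family}

In this section, we allow degenerate families and take data with compact
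support. When there is only one such family, as in gas dynamics, the
traveling waves turn out to be the only global solutions.

\begin{theorem}\label{deg}
Assume (H1) and (H2). Let $k$ and $m$ be the smallest and the largest index
of a degenerate family. Let $u$ be a global classical solution with
$u_0=\bu$ outside $[\alpha,\beta]$.
\begin{itemize}
\item[(i)] $u=\bu$ outside the region
$\alpha+\lambda_k(\bu)t\le x\le\beta+\lambda_m(\bu)t$.
\item[(ii)] Suppose that $k=m$ and that the system is strictly hyperbolic in
$\Omega$. Let $\mathcal{C}$ be the maximal integral curve of $r_m$ through
$\bu$, and suppose that $\inf_{\mathcal{C}}|\lambda_j-\lambda_m|>0$ for
$j\ne m$. Then $u_0$ takes its values in $\mathcal{C}$, and
$u(t,x)=u_0(x-\lambda_m(\bu)t)$.
\end{itemize}
\end{theorem}

\paragraph{Proof.}
Step 1 of the preceding proof did not use nondegeneracy, and Step 2 used it
only for the family being crossed. By Lemma \ref{small} with $a=e=0$, we
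have $u=\bu$ for $x\ge\beta+\sigma_nt$. Apply Step 2 to the families
$n,\dots,m+1$, each time with $P_0=(0,\beta)$ and $a_0=0$. By (\ref{wedge}),
$u=\bu$ for $x\ge\beta+\sigma_mt$. By reducing $d$, we can take $\sigma_m$
arbitrarily close to $\lambda_m(\bu)$. The reflection $x\mapsto-x$ gives the
other half of (i).

For (ii), we pass to a moving frame in which $\lambda_m(\bu)=0$. Then
$u=\bu$ outside the strip $\alpha\le x\le\beta$. Choose $\kappa>0$ with
$|\lambda_j-\lambda_m|\ge2\kappa$ on $\mathcal{C}$ for $j\ne m$, and let
$G=\{t\ge0,\ x+\kappa t\ge\beta\}$. Consider the numbers $x_*\le\beta$ such
that
\begin{equation}
u_t=0\quad\text{and}\quad\lambda_m(u)=0\qquad\text{in }G\cap\{x\ge x_*\}.
\label{stat}
\end{equation}
They form a closed interval that contains $\beta$. We show that it has no
least element.

Assume (\ref{stat}). In that region $A(u)u_x=0$, so $u_x$ is parallel to
$r_m$ and $u$ takes its values in $\mathcal{C}$. On the ray
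$H=G\cap\{x=x_*\}$, $u$ equals a constant $u_*\in\mathcal{C}$. We use
Section 2 with $u_*$ in place of $\bu$, and with $d$ so small that
$\Lambda_m\subset(-\kappa,\kappa)$ and the other $\Lambda_j$ avoid
$[-\kappa,\kappa]$. Then $H$ is an $m$-curve. Let $\Gamma_m$ be the part of
the line $x+\kappa t=\beta$ with $x_*-\delta\le x\le x_*$. Let $D$ be the
union of the forward $m$-curves from $\Gamma_m$. As in Step 2, $D$ is
determined with respect to $\kappa t-x$ by $\Gamma_m$ and by $\Gamma_j=H$,
$j\ne m$. All the $\omega_j$ vanish along $H$, and
$a=\int_{\Gamma_m}|\omega_m|\to0$ as $\delta\to0$. For small $\delta$, Lemma
\ref{small} and Lemma \ref{basic}(a), (c) give
\[
\sum_{j\ne m}V_j(D)\le CI(D)\le Ca\sum_{j\ne m}V_j(D)
\le\frac12\sum_{j\ne m}V_j(D)<\infty .
\]
Hence $w_j=0$ in $D$ for $j\ne m$. Thus $u$ is constant on each $m$-curve in
$D$, and these curves are rays of slope $\lambda_m(u)$. A ray of nonzero
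slope would carry a state other than $\bu$ out of the strip
$\alpha\le x\le\beta$. So all the slopes are zero, and (\ref{stat}) holds
with $x_*-\delta$ in place of $x_*$.

It follows that (\ref{stat}) holds in all of $G$. For
$t\ge(\beta-\alpha)/\kappa$, the solution is therefore stationary, with
values in $\mathcal{C}$. Classical solutions of a strictly hyperbolic system
are unique in both directions of time \cite[Section 7.8]{Daf}. Hence $u$ is
stationary for all $t\ge0$. \eop

We now apply the theorem to the equations of a polytropic gas,
\begin{equation}
\rho_t+(\rho v)_x=0,\qquad v_t+vv_x+\frac{p_x}{\rho}=0,\qquad
S_t+vS_x=0,\qquad p=e^S\rho^\gamma,  \label{euler}
\end{equation}
where $\gamma>1$ and $\rho>0$.

\begin{corollary}\label{gas}
Let the initial data for (\ref{euler}) be $C^1$, with positive density, and
equal to one constant state outside a bounded interval. The classical
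solution is global if and only if the initial velocity and pressure are
constant. Otherwise $(\rho_x,v_x,S_x)$ becomes unbounded in finite time.
\end{corollary}

\paragraph{Proof.}
Constant velocity and pressure give a traveling wave. For the converse,
recall that $-\rho S$ is an entropy with positive definite Hessian in the
conserved variables, so (H2) holds. The speeds are $v$ and
$v\pm\sqrt{\gamma p/\rho}$, and the two acoustic families are genuinely
nonlinear. On the curve $\mathcal{C}$, $v$ and $p$ are constant.

By Theorem \ref{deg}(i), a global solution is constant outside a strip. So
every particle path goes back to $t=0$, and $S$ stays within its initial
range. We may therefore restrict $\Omega$ to a bounded range of $S$. The
sound speed then has a positive lower bound on $\mathcal{C}$, and Theorem
\ref{deg}(ii) applies.

If the derivatives are bounded on a finite time interval, then integration
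along particle paths bounds $\log\rho$, $S$ and $v$. The solution can then
be continued by the local existence theorem recalled in the next section.
\eop

\section{The mechanism of breakdown}

In this section, the system is strictly hyperbolic in all of $\Omega$, and
no entropy is needed. Recall that $C^1$ data with values in a compact subset
of $\Omega$ and with bounded derivative have a unique classical solution of
the same kind on a time interval that depends only on the compact set and on
the bound \cite[Section 7.8]{Daf}.

For a solution on $[0,T)\times\R$, we say that the $i$-th family
\emph{focuses} if the integrals
$\int_{t_1}^{t_2}\partial_x[\lambda_i(u)]\,dt$, taken along all
$i$-characteristics and for all $0\le t_1<t_2<T$, are not bounded below.
This means that the distance between neighboring characteristics is reduced
by arbitrarily large factors.

\begin{theorem}\label{mech}
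Let $u$ be a classical solution on $[0,T)\times\R$, $T<\infty$. Suppose that
$u_x$ is bounded on $[0,T']\times\R$ for each $T'<T$, but not on
$[0,T)\times\R$. Then at least one of the following holds:
\begin{itemize}
\item[(a)] the values of $u$ lie in no compact subset of $\Omega$;
\item[(b)] $\Var u(t,\cdot)\to\infty$ as $t\to T$;
\item[(c)] a family that is not linearly degenerate focuses.
\end{itemize}
\end{theorem}

\paragraph{Proof.}
Assume that all three fail, and let the compact set $K\subset\Omega$ contain
the values of $u$. The numbers $d$, $\varepsilon_0$ and $C$ of Section 2 can
be chosen uniformly for $\bu\in K$. Fix $L$ so that all the corresponding
intervals $\Lambda_i$ lie in $(-L/2,L/2)$.

There is a constant $N$ such that, along any arc of an $i$-curve lying in a
set to which Lemma \ref{small} applies,
\begin{equation}
J_i(t_1,y)\le NJ_i(t_2,y)\qquad\text{for }t_1<t_2.  \label{nofocus}
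\end{equation}
If the family is not linearly degenerate, this holds because (c) fails.
Otherwise $\partial_x\mu_i=\sum_{j\ne i}(\nabla\lambda_i\cdot r_j)w_j$, and
it follows from Lemma \ref{basic}(b).

Call $x_0$ \emph{regular} if $u_x$ is bounded near $(T,x_0)$. We shall show
that every point is regular.

\paragraph{Step 1: Small variation implies regularity.}
Suppose that
\begin{equation}
\Var\bigl(u(t_1,\cdot);[x_0-h,x_0+h]\bigr)\le\varepsilon_2,\qquad
h\ge L(T-t_1),  \label{eps}
\end{equation}
where $\varepsilon_2$ is small. The trapezoid $t_1\le t<T$,
$|x-x_0|\le h-L(t-t_1)/2$ is determined by its base with respect to $t$.
Lemma \ref{small} applies with $\bu=u(t_1,x_0)$. Let $M(\tau)$ be the
maximum of all $|w_i|$ over the part of the trapezoid with $t\le\tau$. In
each product $w_jw_k$ in (\ref{wave}), at least one index differs from $i$.
Integrating (\ref{wave}), and using (\ref{nofocus}) and Lemma
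\ref{basic}(b), we get
\[
M(\tau)\le NM(t_1)+CN\varepsilon_2M(\tau).
\]
Fix $\varepsilon_2$ with $CN\varepsilon_2\le1/2$. Then
$M(\tau)\le2NM(t_1)$, and $x_0$ is regular.

Since (b) fails, there are times $t^\nu\uparrow T$ at which the total
variation is uniformly bounded. At any one of these times, (\ref{eps}) holds
for all large $|x_0|$. Hence $u_x$ is uniformly bounded for large $|x|$.

\paragraph{Step 2: The first ray.}
Fix a point, which we take to be $x_0=0$, and let $P_*=(T,0)$. Along a
subsequence, the measures $|u_x(t^\nu,x)|\,dx$ converge vaguely to a finite
measure. Choose $\delta\in(0,LT)$ so that this measure gives $(0,\delta]$ a
mass less than $\varepsilon_2$. For $0<\delta'<\delta$ and large $\nu$, the
variation of $u(t^\nu,\cdot)$ on $[\delta',\delta]$ is less than
$\varepsilon_2$. The triangle
\[
\delta'+L(t^\nu-t)\le x\le\delta-L(t^\nu-t),\qquad t\le t^\nu,
\]
is determined by its top with respect to $-t$. By Lemmas \ref{small} and
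\ref{basic}(b), the variation of $u$ along its left side is at most
$C\varepsilon_2$. Let $\nu\to\infty$ and then $\delta'\to0$. By lower
semicontinuity, $u$ has finite variation near $P_*$ on the ray $x=L(T-t)$.

From now on, $\bu\in K$ is the limit of $u$ at $P_*$ along this ray. Choose
\[
-L=\sigma_0<\Lambda_1<\sigma_1<\dots<\Lambda_n<\sigma_n=L,
\]
and let $R_m=\{x=\sigma_m(t-T),\ t<T\}$. Call $R_m$ good if $u$ has finite
variation on it near $P_*$ and tends to $\bu$ there. Thus $R_0$ is good.

\paragraph{Step 3: Crossing one wedge.}
Suppose that $R_{m-1}$ is good. We show that $R_m$ is good and that the
variation of $u(t,\cdot)$ between these two rays tends to zero as $t\to T$.

Take $P_0\in R_{m-1}$ so close to $P_*$ that the variation $a_0$ of $u$ on
$\Gamma=[P_0,P_*)$ is small. Take $\sigma<\sigma_{m-1}$, with
$\sigma>\Lambda_{m-1}$ if $m>1$. The ray $\ell(s)=P_0+s(1,\sigma)$ meets
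$R_m$ at a point $Q=\ell(s_Q)$ before time $T$. Let $Z$ be the closed
triangle $P_0QP_*$ with the side $[Q,P_*]$ removed. For $s<s_Q$, let $Z_s$
be the part of $Z$ where $y_m\ge y_m(\ell(s))$. From a point of $Z_s$, the
$j$-curve reaches $\Gamma$ within $Z_s$, forward if $j>m$ and backward if
$j<m$. The backward $m$-curve reaches $\ell[0,s]$. Hence $Z_s$ is determined
by $\Gamma_j=\Gamma$, $j\ne m$, and $\Gamma_m=\ell[0,s]$, with respect to
$\sigma_m(t-T)-x$ and with $c_\infty=0$. As before, put
\[
a(s)=C_0a_0+\int_{\ell[0,s]}|\omega_m| .
\]

The $m$-curve from $\ell(s)$ either meets $R_{m-1}$, or meets $R_m$, or
stays in $Z$ and tends to $P_*$. The first two cases are open conditions on
$s\in[0,s_Q]$, and they occur at $s=0$ and $s=s_Q$, respectively. Since the
curves are ordered, the third case occurs exactly on a nonempty interval
$[s_*,s^*]\subset(0,s_Q)$.

If $s<s_*$, every $m$-curve in $Z_s$ leads forward to $\Gamma$. When
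$a(s)\le\varepsilon_0$, Lemmas \ref{small} and \ref{basic}(c) then give
\[
a(s)\le C_0a_0+V_m(Z_s)\le Ca_0+Ca(s)^2 .
\]
For small $a_0$, continuity yields $a(s_*)\le2Ca_0<\varepsilon_0$. We can
therefore fix $s>s_*$ with $a(s)\le\varepsilon_0$, and Lemma \ref{small}
applies to $Z_s$.

By (\ref{nofocus}), an interval of $m$-curves in $Z_s$ cannot shrink to a
point. Hence $s^*=s_*$. The $m$-curve from $\ell(s)$ thus meets $R_m$, and
$Z_s$ contains all points of $Z$ near $P_*$. Apart from the single $m$-curve
from $\ell(s_*)$, every curve of every family lies outside $Z$ for $t$ near
$T$. Lemma \ref{basic}(d) gives $\Var(u;Z(t))\to0$. Lemma \ref{basic}(b)
bounds the variation on segments in $Z_s$ parallel to $R_m$. By lower
semicontinuity, the variation on $R_m$ near $P_*$ is finite. So $R_m$ is
good.

After $n$ steps we find that the variation of $u(t,\cdot)$ on
$|x|\le L(T-t)$ tends to zero. By Step 1, the point $0$ is regular. Thus all
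points are regular. Together with the bound for large $|x|$, this shows that
$u_x$ is bounded on $[0,T)\times\R$, a contradiction. \eop

\begin{corollary}\label{majda}
Suppose that all families are linearly degenerate. Let $u$ be a classical
solution on $[0,T)\times\R$, $T<\infty$, with $u_x$ bounded on
$[0,T']\times\R$ for each $T'<T$. If $u$ stays in a compact subset of
$\Omega$ and $\liminf_{t\to T}\Var u(t,\cdot)<\infty$, then $u$ extends as a
classical solution beyond $T$.
\end{corollary}

\paragraph{Proof.}
By Theorem \ref{mech}, $u_x$ is bounded. The local existence theorem then
continues the solution. \eop

\paragraph{\emph{Remark:}}
Alternative (b) cannot be deleted from Theorem \ref{mech}. The linear system
$\partial_tz_1+\partial_xz_2=0$, $\partial_tz_2+\partial_xz_1=0$ is
invariant under dilations of $z$. Write $z_1+iz_2=re^{i\theta}$,
$-1<\theta<4$. The system then induces one for $u=(2+\theta)e^{i\log r}$ on
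the annulus $1<|u|<6$, with constant speeds $\pm1$. Let $\chi$ be smooth and
bounded, with $0\le\chi'\le1$ and $\chi(x)=x$ on $[-1,1]$, and take
\[
z_1=\tfrac12\bigl(\chi(x+t)+\chi(x-t)\bigr),\qquad
z_2=1-\tfrac12\bigl(\chi(x+t)-\chi(x-t)\bigr).
\]
For $t<1$ we have $z_2>0$, so $2\le|u|\le2+\pi$. However,
$|u_x(t,0)|=1/(1-t)$.

\section{Discussion}

For systems with a convex entropy, Theorem \ref{main} shows that the
smallness assumption in John's theorem is unnecessary. Compact support can
be replaced by finite total variation, and genuine nonlinearity by the
absence of traveling waves, which is also a necessary condition. Apart from
the sign of the entropy, the hypotheses concern only an arbitrarily small
neighborhood of the state at infinity. Corollary \ref{gas} removes the
smallness assumption from Liu's result for a polytropic gas. Unlike the
criteria of \cite{CYZ,CPZ}, it involves no threshold on the strength of the
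compression.

Some questions are not answered here. Our proof is indirect and gives no
upper bound for the life span. With two or more degenerate families, as in
magnetohydrodynamics, we obtain the restriction on the support in Theorem
\ref{deg}(i), but not a description of all global solutions. Theorem
\ref{deg}(ii) is proved only for data with compact support. Finally,
Corollary \ref{majda} assumes a bound on the total variation, so it does not
establish Majda's conjecture for solutions that are merely bounded.

\end{document}
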